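\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bg}{\overline{\mathfrak g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cU}{\mathcal U}
\newcommand{\ocJ}{\overline{\mathcal J}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Def}{Def}
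\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[The integral Hodge conjecture for hyper-K\"ahler manifolds]{Failure of the integral Hodge conjecture in all known deformation types of higher dimensional hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every known deformation type of compact hyper-K\"ahler manifolds of dimension at least $4$ has projective members for which the integral Hodge conjecture fails for cycles of dimension $2$. The counterexamples are dense in natural moduli spaces. They include double EPW sextics of Picard number one, and the compactified intermediate Jacobian fibrations of Laza, Sacc\`a and Voisin for a dense set of cubic fourfolds. The non-algebraic classes are obtained by approximating, $2$-adically, the difference of two projective planes by a Hodge class.
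\end{abstract}

\maketitle

\section*{Introduction}
The known compact hyper-K\"ahler (HK) manifolds of dimension $2n\ge 4$ belong to Beauville's two series $K3^{[n]}$ and $\Kum_n$, or to O'Grady's types $OG6$ and $OG10$. Much of what is known about their algebraic cycles comes from explicit families. One such family is due to Laza, Sacc\`a and Voisin \cite{LSV}. To a general cubic fourfold $Y$ they attach a manifold $\ocJ_Y$ of type $OG10$, fibered in the intermediate Jacobians of the hyperplane sections of $Y$.

This paper asks whether every integral Hodge class on a projective HK manifold is algebraic. For arbitrary varieties the integral Hodge conjecture is false, by Atiyah--Hirzebruch \cite{AH} and Koll\'ar \cite{Ko}. On the other hand, Voisin proved it for Calabi--Yau threefolds and for cubic fourfolds \cite{Vo1,Vo2}, and Mongardi and Ottem \cite{MO} proved it for curve classes on manifolds of type $K3^{[n]}$ and $\Kum_n$. Engel, de Gaay Fortman and Schreieder \cite{EGS} disproved it for the intermediate Jacobian of a very general cubic threefold. That concerns the fibers of $\ocJ_Y$, and does not decide the question for the total space.

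We show that the conjecture fails for surface classes in each of the known types.

\begin{mainthm}
Let $X_0$ be a HK manifold of dimension $2n\ge 4$ and let $M\subset \Pic(X_0)$ be a sublattice. Assume one of the following:
\begin{itemize}
\item[(a)] $X_0$ is of type $K3^{[n]}$ or $\Kum_n$, and $M$ is generated by a class of positive square and divisibility $1$;
\item[(b)] $X_0$ is of type $OG6$ or $OG10$, and $M$ is a unimodular hyperbolic plane.
\end{itemize}
Then, for a dense set of points of the local deformation space $\Def(X_0,M)$, the corresponding manifold $X$ is projective, has $\Pic(X)=M$, and carries a Hodge class $\alpha\in H^{4n-4}(X,\bZ)$ of which no odd multiple is algebraic, even modulo torsion.
\end{mainthm}

Pairs $(X_0,M)$ exist in each of these types, and in case (a) in every even degree. By \cite{MO}, the dimension $2$ of the cycles is the smallest possible in case (a). For fourfolds of known type it is the only dimension that \cite{MO} and the Lefschetz $(1,1)$ theorem leave open.

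We obtain three further results. A dense set of double EPW sextics has nonzero unramified cohomology $H^3_{nr}(X,\bZ/2)$ (Corollary \ref{corEPW}). For the types $K3^{[n]}$ and $OG10$, counterexamples also occur in $4$-dimensional families (Theorem \ref{thmfam}). Finally, $\ocJ_Y$ violates the integral Hodge conjecture for a dense set of cubic fourfolds $Y$, although $Y$ itself satisfies it (Theorem \ref{thmLSV}).

The proof has three steps.

\subsection*{The obstruction} By Wu's formula, a transcendental class has even square on every algebraic surface (Section \ref{secpar}). This is the simplest instance of the fact that Steenrod operations preserve algebraic classes \cite{Br}. The idea of comparing such topological constraints with Hodge theory is not new; see Benoist \cite{Ben} and, for $K$-theory and Severi--Brauer varieties, Hotchkiss \cite{Ho}. The task is to produce a Hodge class on a HK manifold that violates the constraint.

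\subsection*{Planes} A projective plane has an odd intersection form, and every known type has a member containing a Lagrangian $\bP^n$. In Section \ref{secplanes} we show that the class of a plane in such a $\bP^n$ is the square of the class of a line, up to a class that stays Hodge on all deformations. The argument follows the idea behind the atomic Lagrangians of Beckmann \cite{Bec} and Markman \cite{Ma4}. For $K3^{[2]}$ the statement follows from a formula of Hassett and Tschinkel \cite{HT}. Subtracting two monodromy translates of the plane, we obtain an odd class $\beta$ that corresponds to a nilpotent endomorphism $\varphi_0$ of $H^2$.

\subsection*{Approximation} A nonzero Hodge endomorphism of a transcendental lattice is never nilpotent. It can nevertheless be arbitrarily close to $\varphi_0$ in the $2$-adic topology, as we show in Section \ref{secapprox}. This gives a Hodge class congruent to $\beta$ modulo $2$, and the Main Theorem follows in Section \ref{secproof}.

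\subsection*{What remains open} Our examples have complex or real multiplication. We do not decide the conjecture for the very general polarized HK manifold, nor for $\ocJ_Y$ with $Y$ very general, and we obtain no obstruction at odd primes. The paper treats the known deformation types only, and does not address whether others exist.

\subsection*{Notation and Conventions} We write $q(x,y)$ for the Beauville--Bogomolov form and $q(x)=q(x,x)$. The divisibility of $x$ is the positive generator of $q(x,H^2(X,\bZ))$. We use $q$ to identify $H_2(X,\bZ)/\mathrm{torsion}$ with the dual lattice in $H^2(X,\bQ)$. The transcendental lattice is $T(X)=\Pic(X)^\perp$. A class $\alpha\in H_4(X,\bZ)=H^{4n-4}(X,\bZ)$ is viewed as a linear form on $H^4(X,\bC)$. It is a Hodge class if and only if it vanishes on $H^{r,s}$ for $(r,s)\neq(2,2)$. Density always refers to the Euclidean topology. We use freely the local Torelli theorem \cite{Bea}, and the surjectivity of the period map and the projectivity criterion \cite{Hu}.

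\section{A parity obstruction}\label{secpar}

\begin{lemma}\label{leeven}
Let $X$ be a projective HK manifold, let $x\in T(X)$, and let $\alpha\in H_4(X,\bZ)$ be algebraic modulo torsion. Then $\alpha(x^2)$ is even.
\end{lemma}

\begin{proof}
By linearity and resolution of singularities, we may assume that $\alpha=j_*[Z]$ for a morphism $j:Z\to X$ from a smooth projective surface. The linear form $y\mapsto K_Z\cdot j^*y$ equals $q(c,\cdot)$ for some $c\in H^2(X,\bQ)$. It vanishes on $H^{2,0}(X)$, so $c\in\Pic(X)_\bQ$. Hence $K_Z\cdot j^*x=0$. Wu's formula on $Z$ gives
\[
\alpha(x^2)=(j^*x)^2\equiv K_Z\cdot j^*x=0 \pmod 2. \qedhere
\]
\end{proof}

\section{Planes in hyper-K\"ahler manifolds}\label{secplanes}

\subsection{Lattices and monodromy}\label{seclat}
Let $X$ be of known type and of dimension $2n\ge4$, and put $\Lambda=H^2(X,\bZ)$. By \cite{Bea,Ra} there is a decomposition
\begin{equation}\label{eqlat}
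\Lambda=U_1\oplus U_2\oplus U_3\oplus\Lambda'.
\end{equation}
Here $U_i$ has an isotropic basis $e_i,f_i$ with $q(e_i,f_i)=1$, and $\Lambda'$ is even and negative definite. The rank of $\Lambda$ is $23$, $7$, $8$, $24$ for the types $K3^{[n]}$, $\Kum_n$, $OG6$, $OG10$ respectively.

In all four cases, an isometry of $\Lambda$ is a monodromy operator as soon as it has determinant $1$, preserves the orientation of positive $3$-planes, and acts trivially on $\Lambda^\vee/\Lambda$. See \cite{Ma1}, \cite{Ma2}, \cite{MR} and \cite{On} respectively. Eichler transvections have these three properties. Eichler's criterion \cite[Proposition 3.3]{GHS} therefore gives the following.

\begin{lemma}\label{leeichler}
Two primitive vectors of $\Lambda^\vee$ with the same square and the same class in $\Lambda^\vee/\Lambda$ lie in the same monodromy orbit.
\end{lemma}

\subsection{Lagrangian projective spaces}
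The next lemma is well known. We recall a construction that covers the four types at once.

\begin{lemma}\label{lePn}
Each known type of dimension $2n\geq 4$ has a member $X$ with a morphism $j:\bP^n\to X$ such that the class $\ell=j_*[\bP^1]\in\Lambda^\vee$ is primitive and $q(\ell)<0$.
\end{lemma}

\begin{proof}
Let $S$ be a $K3$ or abelian surface with $\NS(S)=\bZ H$, where $H$ is ample. Choose $H^2$ and a line bundle $L$ as follows.
\[
\begin{array}{c|cccc}
\text{type} & K3^{[n]} & \Kum_n & OG6 & OG10\\ \hline
S & K3 & \text{abelian} & \text{abelian} & K3\\
H^2 & 2n-2 & 2n+2 & 2 & 2\\
L & H & H & 2H & 2H
\end{array}
\]
In each case $|L|\cong\bP^n$. For $C\in|L|$, the sheaf $\mathcal O_C$ has Mukai vector $v=(0,L,-L^2/2)$, and it is stable. Indeed, if $L=H$ then $C$ is integral. If $L=2H$, a proper nonzero pure quotient of $\mathcal O_C$ is $\mathcal O_{C'}$ with $[C']=H$, and
\[
\frac{\chi(\mathcal O_{C'})}{H\cdot C'}=-\frac12>-1=\frac{\chi(\mathcal O_C)}{H\cdot C}.
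\]

Let $N$ be the moduli space of semistable sheaves with Mukai vector $v$. When $S$ is abelian, replace it by its Albanese fiber containing the sheaves $\mathcal O_C$. Put $X=N$ if $L=H$, and let $X$ be O'Grady's resolution of $N$ if $L=2H$. By \cite{Yo} and \cite{PR}, $X$ has the stated type, and the determinant of cohomology defines an isometric embedding $\theta:v^\perp\to H^2(X,\bZ)$. Over $\bQ$, the orthogonal complement of its image is zero if $L=H$, and is spanned by the exceptional divisor if $L=2H$. The sheaves $\mathcal O_C$ define a morphism $j:|L|\to X$ that avoids this divisor.

Over a pencil, the family of the sheaves $\mathcal O_C$ has $K$-theory class $\mathcal O-L^{-1}\boxtimes\mathcal O(-1)$. Let $a=v(\mathcal O_S)$. Since $v=a-v(L^{-1})$, we get $\ell\cdot\theta(y)=\pm\langle a,y\rangle$ for $y\in v^\perp$, with a sign independent of $y$. Taking $y=(0,0,1)$ shows that $\ell$ is primitive. Moreover $\pm\ell$ is the image under $\theta$ of the orthogonal projection of $a$ to $v^\perp$. Therefore
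\[
q(\ell)=a^2-\frac{\langle a,v\rangle^2}{v^2}=a^2-\frac{L^2}{4},
\]
which is negative because $a^2\in\{-2,0\}$.
\end{proof}

\subsection{The class of a plane}\label{secLLV}
We recall the results of Looijenga--Lunts and Verbitsky \cite{LL,Ve}; see also \cite[\S2]{GKLR}. For $x\in\Lambda_\bQ$ with $q(x)\ne0$, the cup product operator $L_x$ is part of an $\mathfrak{sl}_2$-triple $(L_x,h,L_x^*)$, where $h$ acts on $H^i(X,\bQ)$ by $i-2n$. These triples generate a Lie algebra
\[
\fg\cong\so(\Lambda_\bQ\oplus U_\bQ),
\]
where $U=\langle e,f\rangle$ is a further hyperbolic plane. The operators $L_x$ and $L_x^*$ correspond to nonzero multiples of $f\wedge x$ and $e\wedge x$. The derived algebra $\bg$ of the degree zero part of $\fg$ is $\so(\Lambda_\bQ)$. The Weil operator, which acts by $\sqrt{-1}\,(r-s)$ on $H^{r,s}(X)$, belongs to $\bg_\bR$. The subalgebra generated by $H^2(X,\bQ)$ is an irreducible $\fg$-module of multiplicity one, and its degree $4$ part is $\Sym^2\Lambda_\bQ$.

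Let $A\subset H^{\mathrm{even}}(X,\bQ)$ be the sum of the other isotypic components, so that $A^0=A^2=0$. We obtain a decomposition
\begin{equation}\label{eqH4}
H^4(X,\bQ)=\Sym^2\Lambda_\bQ\oplus I\oplus R,\qquad I=(A^4)^{\bg},\quad R=\bg\cdot A^4 .
\end{equation}
It depends only on the graded ring $H^*(X,\bQ)$, hence is preserved by parallel transport. The three summands are $\bg$-stable, so they are Hodge substructures, and $I$ is of type $(2,2)$.

\begin{definition}\label{defplane}
A class $\pi\in H_4(X,\bZ)$ is a \emph{plane class with line $\ell\in\Lambda^\vee$} if it vanishes on $R$ and satisfies $\pi(xy)=q(\ell,x)\,q(\ell,y)$ for all $x,y\in\Lambda$.
\end{definition}

\begin{prop}\label{propplane}
Let $j:\bP^n\to X$ be a morphism such that $\ell=j_*[\bP^1]$ satisfies $q(\ell)\neq0$. Then $\pi=j_*[\bP^2]$ is a plane class with line $\ell$.
\end{prop}

\begin{proof}
The formula for $\pi(xy)$ is clear, so we need to show that $\pi(R)=0$. Consider the linear form
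\[
\tau(z)=\int_{\bP^n}j^*z
\]
as a vector in the $\fg$-module dual to $H^*(X,\bC)$. It is killed by $h$, since $\bP^n$ has half the dimension of $X$. It is killed by $L_x$ for $x\in\ell^\perp$, since then $j^*x=0$. In a finite dimensional $\mathfrak{sl}_2$-module, a highest weight vector of weight $0$ is invariant. So $\tau$ is also killed by $L_x^*$ for all non-isotropic $x\in\ell^\perp$. As $\ell^\perp$ is nondegenerate, these operators generate $\so(\ell^\perp\oplus U_\bQ)$. Hence $\tau$ is invariant under a subalgebra $\so_{b-1}\subset\so_b=\fg_\bC$, where $b=b_2(X)+2$.

Write $A_\bC=\bigoplus A_i$ with $A_i$ irreducible, and suppose that $\tau|_{A_i}\ne0$. By the branching rule from $\so_b$ to $\so_{b-1}$ \cite[\S8.1]{GW}, the only irreducible modules with a nonzero $\so_{b-1}$-invariant are the modules of harmonic polynomials of some degree $d$. The lowest graded piece of such a module is the line spanned by $e^d$, on which $\bg$ acts trivially. Since $A^0=A^2=0$, the space $A_i^4$ is either zero or this lowest piece. In both cases $\bg\cdot A_i^4=0$.

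It follows that $R$ is contained in a $\fg$-submodule on which $\tau$ vanishes. Choose $y\in\Lambda_\bQ$ with $q(\ell,y)=1$. For $z\in R$ we get $\pi(z)=\tau(y^{n-2}z)=0$.
\end{proof}

\subsection{The difference of two planes}

\begin{cor}\label{corbeta}
Let $X_0$ be of known type and of dimension at least $4$. Fix a decomposition \eqref{eqlat} of $\Lambda=H^2(X_0,\bZ)$ and put $u=e_3$. There exist $\ell\in(U_2\oplus\Lambda')_\bQ$ with $q(\ell)\ne0$ and $\beta\in H_4(X_0,\bZ)$ such that $\beta(R)=0$ and $\beta(xy)=q(\varphi_0x,y)$ for all $x,y\in\Lambda$, where
\begin{equation}\label{eqphi0}
\varphi_0(x)=q(u,x)\,\ell+q(\ell,x)\,u+q(u,x)\,u .
\end{equation}
In particular, $\beta(f_3^2)=1$.
\end{cor}

\begin{proof}
Plane classes are preserved by parallel transport. By Lemma \ref{lePn} and Proposition \ref{propplane}, $X_0$ thus has a plane class whose line $\ell_0$ is primitive in $\Lambda^\vee$ and non-isotropic. Write $\ell_0=a+c$ with $a\in U_1\oplus U_2\oplus U_3$ and $c\in(\Lambda')^\vee$, and set
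\[
\ell=e_2+\tfrac12q(a)f_2+c .
\]
The vectors $\ell_0$, $\ell$ and $\ell+u$ are primitive in $\Lambda^\vee$, and have the same square and the same class modulo $\Lambda$. By Lemma \ref{leeichler}, there are plane classes $\pi$ and $\pi'$ with lines $\ell$ and $\ell+u$. Take $\beta=\pi'-\pi$.
\end{proof}

\section{Hodge endomorphisms close to a nilpotent operator}\label{secapprox}
Let $(V,q)$ be a rational quadratic space of signature $(2,2k-2)$, with $k\ge3$. Each point of
\[
D_V=\{[\sigma]\in\bP(V_\bC)\mid q(\sigma)=0,\ q(\sigma,\bar\sigma)>0\}
\]
defines a Hodge structure of $K3$ type on $V$. Suppose given isotropic vectors $u,u^*\in V$ with $q(u,u^*)=1$, and a vector $\ell\in V$ orthogonal to both, with $m:=q(\ell)\ne0$. Let $\varphi_0$ be the self-adjoint operator \eqref{eqphi0}.

\begin{prop}\label{propapprox}
Let $\Omega\subset D_V$ be a nonempty open set, and let $\cU$ be a neighborhood of $\varphi_0$ in the space of self-adjoint endomorphisms of $V\otimes\bQ_2$. Then there is a point of $\Omega$ whose Hodge structure has no nonzero rational class of type $(1,1)$, and has a rational Hodge endomorphism $\varphi\in\cU$.
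\end{prop}

We construct $\varphi$ as a polynomial in the square of an operator $\psi\in\so(V)$. The operator $\psi$ is prescribed at $2$, at an auxiliary prime, and at infinity. The next two lemmas provide the conditions at the finite places.

\begin{lemma}\label{le2}
There exist $\psi_2\in\so(V)$ and $P\in\bQ[t]$ such that $P(\psi_2^2)\in\cU$ and $\psi_2^2$ has $k$ distinct rational eigenvalues.
\end{lemma}

\begin{proof}
Let $\lambda\in\bQ$ be nonzero and $2$-adically small. Put
\[
s=\frac{\lambda^2}{\lambda+m},\qquad u_s=u+\frac s2\,u^*,
\]
so that $q(u_s)=s$. Define $\varphi_s$ by \eqref{eqphi0} with $u_s$ in place of $u$. This operator vanishes on the orthogonal complement of the nondegenerate plane $\langle\ell,u_s\rangle$, and
\[
\varphi_s(\ell)=m\,u_s,\qquad\varphi_s(u_s)=s\,\ell+s\,u_s .
\]
Its characteristic polynomial on this plane is $t^2-st-ms$. The roots are $\lambda$ and $\lambda'=-m\lambda/(\lambda+m)$, which are distinct and nonzero.

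Fix two mutually orthogonal non-isotropic lines in $\langle\ell,u,u^*\rangle^\perp$, independent of $\lambda$, and let $p_1,p_2$ be the orthogonal projections onto them. The self-adjoint operator
\[
\varphi'=\varphi_s+\lambda p_1+\lambda'p_2
\]
tends $2$-adically to $\varphi_0$ as $\lambda\to0$, so we may assume that $\varphi'\in\cU$. It is diagonalizable over $\bQ$, with eigenspaces of dimensions $2$, $2$ and $2k-4$. Hence $V$ is the orthogonal sum of $k$ nondegenerate planes, on each of which $\varphi'$ is a scalar.

On a nondegenerate plane, the square of a nonzero skew-adjoint operator is a nonzero scalar. After rescaling on each plane, we obtain $\psi_2\in\so(V)$ whose square acts on the $k$ planes by distinct scalars. By interpolation, $\varphi'$ is a polynomial in $\psi_2^2$.
\end{proof}

\begin{lemma}\label{lep}
Let $p\ge5$ be a prime and let $\overline V$ be a nondegenerate quadratic space of dimension $2k$ over $\bF_p$. There exists $\psi_p\in\so(\overline V)$ with characteristic polynomial $g(t^2)$, where $g$ is irreducible of degree $k$.
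\end{lemma}

\begin{proof}
Let $K=\bF_{p^k}$. For $a\in K^*$, the form $\Tr_{K/\bF_p}(z_1^2-az_2^2)$ on $K^2$ has discriminant $N_{K/\bF_p}(-a)$ modulo squares. The norm is surjective, so for some $a$ this form is isometric to $\overline V$. We may multiply $a$ by any nonzero square. The coset $a(K^*)^2$ has $(p^k-1)/2$ elements, while the proper subfields of $K$ together have fewer than $2p^{k/2}$. So we can assume that $a$ generates $K$ over $\bF_p$. The operator $\psi_p(z_1,z_2)=(az_2,z_1)$ is skew-adjoint, and its characteristic polynomial is $g(t^2)$, where $g$ is the minimal polynomial of $a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propapprox}]
Let $\psi_2$ and $P$ be as in Lemma \ref{le2}. Fix a lattice in $V$ and a prime $p\ge5$ at which it is unimodular, and apply Lemma \ref{lep} to its reduction modulo $p$. Finally, let $[\sigma_0]\in\Omega$. Write $V_\bR$ as the orthogonal sum of the positive plane $\langle\operatorname{Re}\sigma_0,\operatorname{Im}\sigma_0\rangle$ and $k-1$ negative planes. Choose $\psi_\infty\in\so(V_\bR)$ that preserves these planes and has distinct nonzero eigenvalues. Then $\sigma_0$ is an eigenvector of $\psi_\infty$.

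By weak approximation in the vector space $\so(V)$, there is a rational $\psi\in\so(V)$ that is as close as we wish to $\psi_2$ over $\bQ_2$ and to $\psi_\infty$ over $\bR$, and that is $p$-integral with reduction $\psi_p$. The condition at $2$ ensures that $\varphi:=P(\psi^2)$ lies in $\cU$.

By the condition at infinity, $\psi$ has simple, nonzero, purely imaginary eigenvalues. Indeed, its eigenvectors $w$ are close to those of $\psi_\infty$, so $q(w,\bar w)\ne0$, and this forces the eigenvalue of $w$ to be imaginary. Let $\sigma$ be an eigenvector close to $\sigma_0$, with eigenvalue $\mu$. Skew-adjointness gives $2\mu\,q(\sigma)=0$, so $[\sigma]\in\Omega$. The operator $\psi$ preserves $\bC\sigma$, $\bC\bar\sigma$ and their orthogonal complement. Thus $\psi$ and $\varphi$ are Hodge endomorphisms at $[\sigma]$.

The characteristic polynomial of $\psi$ is $G(t^2)$, where $G\in\bQ[t]$ is irreducible by the condition at $p$. The space $V'$ of rational $(1,1)$-classes is stable under $\psi$, and $G(\psi^2)=0$. If $V'\ne0$, every root of $G$ is therefore an eigenvalue of $\psi^2$ on $V'_\bC$. This applies to the root $\mu^2$. But the $\mu^2$-eigenspace of $\psi^2$ is $\bC\sigma\oplus\bC\bar\sigma$, which contains no nonzero class of type $(1,1)$. Hence $V'=0$.
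\end{proof}

\section{Non-algebraic Hodge classes}\label{secproof}

\subsection{Proof of the Main Theorem}
Let $X_0$, $\beta$ and $\varphi_0$ be as in Corollary \ref{corbeta}. We identify the cohomology of a deformation of $X_0$ with that of $X_0$ by a parallel transport.

\begin{prop}\label{propcrit}
There is a neighborhood $\cU$ of $\varphi_0$ in the space of self-adjoint endomorphisms of $\Lambda\otimes\bQ_2$ with the following property. Let $X$ be a projective deformation of $X_0$ such that $f_3\in T(X)$ and $H^2(X,\bQ)$ has a Hodge endomorphism $\varphi\in\cU$. Then $X$ carries a Hodge class $\alpha\in H_4(X,\bZ)$ of which no odd multiple is algebraic modulo torsion.
\end{prop}

\begin{proof}
For a self-adjoint endomorphism $\eta$ of $\Lambda_\bQ$, use \eqref{eqH4} to define $\gamma_\eta\in H_4(X_0,\bQ)$ by
\[
\gamma_\eta(xy)=q(\eta x,y)\quad\text{for }x,y\in\Lambda_\bQ,\qquad\gamma_\eta(I\oplus R)=0 .
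\]
The map $\eta\mapsto\gamma_\eta$ is linear. We can therefore choose $\cU$ so that $\gamma_{\varphi-\varphi_0}$ lies in the image of $2H_4(X_0,\bZ)\otimes\bZ_2$ for all $\varphi\in\cU$.

Let $X$ and $\varphi$ be as in the statement. As $\varphi$ is rational, there are an odd integer $d$ and a class $\gamma\in H_4(X,\bZ)$ with $d\,\gamma_{\varphi-\varphi_0}=2\gamma$ in $H_4(X,\bQ)$. Put
\[
\alpha=d\beta+2\gamma\in H_4(X,\bZ).
\]
We check on the three summands of \eqref{eqH4} that $\alpha$ is a Hodge class. It vanishes on $R$. The summand $I$ has type $(2,2)$ and imposes no condition. On $\Sym^2\Lambda_\bQ$ we have $\alpha(xy)=d\,q(\varphi x,y)$. Since $\varphi$ is a Hodge endomorphism, this form vanishes on all components of type other than $(2,2)$.

Finally, $\alpha(f_3^2)=d+2\gamma(f_3^2)$ is odd. As $f_3\in T(X)$, the conclusion follows from Lemma \ref{leeven}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
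We can choose the decomposition \eqref{eqlat} so that $M\subset U_1$. In case (a), Lemma \ref{leeichler} shows that a generator of $M$ is equivalent to $e_1+cf_1$ for some $c>0$. In case (b), it shows that a primitive isotropic vector $w\in M$ is equivalent to $e_1$, and then $M^\perp\cong w^\perp/\bZ w\cong U_2\oplus U_3\oplus\Lambda'$.

Let $V=M_\bQ^\perp$. This space has exactly two positive directions. Its dimension is $22$ for the types $K3^{[n]}$ and $OG10$, and $6$ for the types $\Kum_n$ and $OG6$. It contains $\ell$, $u=e_3$ and $u^*=f_3$, and $\varphi_0$ vanishes on $M$. The period map identifies $\Def(X_0,M)$ with an open subset of $D_V$.

Let $\cU$ be as in Proposition \ref{propcrit}, and extend endomorphisms of $V$ by zero on $M_\bQ$. By Proposition \ref{propapprox}, every nonempty open subset of $\Def(X_0,M)$ contains a point $X$ with a Hodge endomorphism $\varphi\in\cU$ and with no nonzero rational $(1,1)$-class in $V$. Since $M$ is primitive, $\Pic(X)=M$. Hence $X$ is projective and $f_3\in T(X)$, and Proposition \ref{propcrit} applies.
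\end{proof}

\subsection{The case of fourfolds}
Smooth double EPW sextics form a locally complete family of manifolds of type $K3^{[2]}$, with a polarization of square $2$ and divisibility $1$ \cite{OG}. Let $Z^4(X)$ be the group of integral Hodge classes of degree $4$ modulo algebraic classes.

\begin{cor}\label{corEPW}
For a dense set of double EPW sextics $X$, the Picard number is $1$, the group $Z^4(X)$ is finite of even order, and $H^3_{nr}(X,\bZ/2)\ne0$.
\end{cor}

\begin{proof}
Let $X$ be one of the manifolds constructed above. We show that $Z^4(X)$ is finite. The Hodge structure $V=T(X)_\bQ$ is irreducible, and $\bQ[\psi]$ has dimension $\dim V$. So $\bQ[\psi]$ is the full field of Hodge endomorphisms of $V$. It is generated by the Hodge isometry $(1+\psi)(1-\psi)^{-1}$, which we extend by the identity on $M_\bQ$.

For projective manifolds of type $K3^{[n]}$, rational Hodge isometries of $H^2$ are algebraic \cite{Ma3}, and the Lefschetz standard conjecture holds \cite{CM}. Hence all rational Hodge classes in $H^2(X)\otimes H^2(X)$ are algebraic on $X\times X$. Since $H^4(X,\bQ)=\Sym^2H^2(X,\bQ)$, restriction to the diagonal shows that $Z^4(X)$ is finite.

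Its order is even by the Main Theorem. By \cite[Th\'eor\`eme 3.7]{CTV}, the group $H^3_{nr}(X,\bZ/2)$ surjects onto the $2$-torsion of $Z^4(X)$.
\end{proof}

\begin{remark}
The method needs some condition on the divisibility in case (a). Let $X$ be projective of type $K3^{[2]}$, with a primitive divisor class $\delta$ of divisibility $2$. Hilbert squares and varieties of lines of cubic fourfolds are examples. Then $x^2-\delta x$ is divisible by $2$ for all $x\in H^2(X,\bZ)$ (see \cite{BNS}). So every integral Hodge class $\alpha$ satisfies $\alpha(x^2)\equiv\alpha(\delta x)=0\pmod 2$ for $x\in T(X)$, and Lemma \ref{leeven} gives no obstruction.
\end{remark}

\subsection{Families of counterexamples}

\begin{theorem}\label{thmfam}
For each of the types $K3^{[n]}$, $n\ge2$, and $OG10$, there is a family of projective HK manifolds with $4$ moduli whose very general member violates the integral Hodge conjecture for cycles of dimension $2$.
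\end{theorem}

\begin{proof}
Let $V$ be the sum of $(U_2\oplus U_3)_\bQ$ and a plane in $\Lambda'_\bQ$, chosen so that $\ell\in V$. Then $V$ has signature $(2,4)$, and $V^\perp$ has signature $(1,16)$ or $(1,17)$. Fix mutually orthogonal non-isotropic vectors $w_{ij}\in V^\perp$, for $1\le i\le3$ and $1\le j\le4$. Let $p_{ij}$ be the orthogonal projection onto $w_{ij}$.

Apply the construction of Section \ref{secapprox} to $V$. It gives a totally real cubic field $F=\bQ[\psi^2]$ and an element $\varphi\in F$. For $\psi$ close enough to $\psi_2$, the prime $2$ splits completely in $F$. Let $\lambda_1,\lambda_2,\lambda_3\in\bQ_2$ be the images of $\varphi$. We can take $\varphi$ as close as we wish to the nonzero nilpotent operator $\varphi_0$. Then $\varphi$ is not a scalar, so it generates $F$, and its eigenvalues $\lambda_i$ are as small as we wish. We may therefore assume that
\begin{equation}\label{eqfam}
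\varphi+\sum_{i,j}\lambda_i\,p_{ij}
\end{equation}
lies in the interior of the neighborhood $\cU$ of Proposition \ref{propcrit}.

Choose totally negative elements $a_1,\dots,a_4\in F$ such that the $i$-th image of $a_j$ in $\bQ_2$ is $q(w_{ij})$ modulo squares. Let $V'=F^4$, with the form $\Tr_{F/\bQ}(\sum a_jz_j^2)$. There is an isometric embedding $V'\otimes\bQ_2\to V^\perp\otimes\bQ_2$ sending the twelve coordinate lines to the lines $\bQ_2w_{ij}$. There is also a rational isometric embedding $V'\to V^\perp$, by the Hasse--Minkowski theorem, since the signatures allow it and the codimension is at least $3$. By Witt's theorem the two embeddings differ by an element of $\SO(V^\perp)(\bQ_2)$, and $\SO(V^\perp)(\bQ)$ is dense in this group. So we can take the rational embedding arbitrarily close to the $2$-adic one.

Let $\widetilde\varphi$ act as $\varphi\in F$ on the $F$-vector space $V\oplus V'$, and as zero on its orthogonal complement. It is close to \eqref{eqfam}, so $\widetilde\varphi\in\cU$. One eigenspace $E\subset(V\oplus V')_\bR$ of $\widetilde\varphi$ has signature $(2,4)$. The periods $[\sigma]$ with $\sigma\in E_\bC$ form a $4$-dimensional domain, along which $\widetilde\varphi$ is a Hodge endomorphism. The corresponding manifolds are projective, since $(V\oplus V')^\perp$ contains a positive class. At a very general point, a rational $(1,1)$-class is orthogonal to $E$, hence to its Galois conjugates, hence to $V\oplus V'$. Thus $f_3$ is transcendental, and Proposition \ref{propcrit} applies.
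\end{proof}

\section{The case of the intermediate Jacobian fibration}\label{secLSV}
By \cite{LSV}, over a Zariski open set $W$ of the space of smooth cubic fourfolds there is a family of projective manifolds $\ocJ_Y$ of type $OG10$. Each has a Lagrangian fibration over $\bP^5$ and a relative theta divisor $\Theta$.

\begin{theorem}\label{thmLSV}
For a dense set of cubic fourfolds $Y\in W$, the manifold $\ocJ_Y$ has Picard number $2$ and carries a Hodge class in $H^{16}(\ocJ_Y,\bZ)$ of which no odd multiple is algebraic, even modulo torsion.
\end{theorem}

\begin{proof}
Let $\xi$ be the pull-back of the hyperplane class of $\bP^5$. Then $q(\xi)=0$, and $\Theta^5\xi^5=5!$ because the fibers are principally polarized. The Fujiki relation $\int y^{10}=945\,q(y)^5$ of \cite{Ra} gives $\Theta^5\xi^5=5!\,q(\Theta,\xi)^5$. So $q(\Theta,\xi)=1$, and $M=\langle\Theta,\xi\rangle$ is a unimodular hyperbolic plane. Put $V=M_\bQ^\perp$. Locally on $W$, the period map of $\ocJ_Y$ takes values in the $20$-dimensional domain $D_V$. By the Main Theorem, it suffices to show that this map is generically submersive.

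In \cite[\S1]{LSV}, the symplectic form is obtained from a generator of $H^{3,1}(Y)$ by an algebraic correspondence. This gives a nonzero morphism of Hodge structures
\[
H^4(Y,\bQ)_{\mathrm{prim}}(1)\longrightarrow H^2(\ocJ_Y,\bQ).
\]
For very general $Y$ the source is irreducible of dimension $22$, so it maps isomorphically onto $V$. The period of $\ocJ_Y$ then determines the period of $Y$ up to countably many choices. The period map of cubic fourfolds has rank $20$, so the period map of $\ocJ_Y$ has generic rank $20$ as well.
\end{proof}

\end{document}
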